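\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\title{The Roberts--Venkatesh Conjecture with One Extra Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Roberts and Venkatesh conjectured that if a set $\cP$ contains the primes dividing the order of a nonabelian finite simple group $T$, then infinitely many $A_m$ or $S_m$ number fields are unramified outside $\cP$. We prove this when $\cP$ also contains one non-Wieferich prime larger than $|T|^2/4$. For $T=A_5$ no size condition is needed. The conjecture holds for $\{2,3,5,7\}$, and for $\{2,3,5,q\}$ whenever the prime $q\ge 7$ is not Wieferich to all three bases $2$, $3$, $5$. The fields are the fibers of Hurwitz covers over explicit branch loci $(z-1)(z^{q^k}-t)=0$.
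\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Malle and Roberts \cite{MR} asked whether a finite set of primes $\cP$ can contain the ramified primes of infinitely many full number fields. Here a field of degree $m$ over $\Q$ is \emph{full} if its Galois closure has group $A_m$ or $S_m$. By Hermite's theorem the degrees of such fields would have to be unbounded, and Bhargava's mass heuristic \cite{Bh}, summed over all degrees, predicts that the answer is no \cite{R1}. Roberts and Venkatesh were led to the opposite answer by the geometry of Hurwitz spaces. For a finite group $T$, write $\cP_T$ for the set of primes dividing $|T|$.

\begin{Conjecture}[\cite{RV}]\label{conj}
If $\cP\supseteq\cP_T$ for some nonabelian finite simple group $T$, then the full fields unramified outside $\cP$ are infinite in number.
\end{Conjecture}

They constructed covers of $\Q$-varieties with full monodromy, arbitrarily large degree, and good reduction outside $\cP_T$. The missing step is to show that enough fibers over $\cP$-integral points are full. Each base has only finitely many such points up to equivalence, so Hilbert's irreducibility theorem does not apply. The computations of \cite{R2} support the conjecture, but we have found no proof in the literature for any $\cP$.

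In this paper we supply the missing step at the cost of one extra prime.

\begin{Theorem}\label{A5}
Let $q\ge7$ be a prime such that at least one of $2^{q-1}$, $3^{q-1}$, $5^{q-1}$ is not congruent to $1$ modulo $q^2$. Then there are infinitely many full fields unramified outside $\{2,3,5,q\}$.
\end{Theorem}

No prime is known to violate the hypothesis. Below $6.7\times10^{15}$ the only solutions of $2^{q-1}\equiv1 \pmod{q^2}$ are $1093$ and $3511$, and neither is a solution for the base $3$ \cite{DK}. So apart from such hypothetical primes, Conjecture~\ref{conj} holds for every $\cP$ that properly contains $\{2,3,5\}$.

For other simple groups we need the extra prime to be large. In \S\ref{defs} we define an explicit number $\Lambda(T)\le|T|^2$.

\begin{Theorem}\label{general}
Let $T$ be a nonabelian finite simple group, and let $\cP$ contain $\cP_T$ and a prime $q>\Lambda(T)/4$. Suppose either that $2^{q-1}\not\equiv1\pmod{q^2}$, or that $\cP$ contains the prime factors of $q-1$. Then there are infinitely many full fields unramified outside $\cP$.
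\end{Theorem}

We do not prove the whole conjecture. In particular the minimal sets, such as $\{2,3,5\}$ itself, remain open; see \S\ref{conclusion}.

\subsection{The full-fiber theorem}
Both results follow from an irreducibility theorem in which one rational number serves for infinitely many covers. We call it the full-fiber theorem. A typical case is the following.

\medskip
\noindent\emph{For all large $k$, the group $\Gal(\overline\Q/\Q)$ acts as the alternating or symmetric group on the set of Galois covers of $\PP^1$ with group isomorphic to $A_5$, branched to order two at the roots of $(z-1)(z^{7^k}-2401)$ and nowhere else.}
\medskip

The proof goes as follows. Put $N=q^k$. The branch loci $(z-1)(z^N-w)=0$ give a full cover of the $w$-line, unramified outside $\{0,1,\infty\}$. If the fiber over $w=t$ is not full, then an associated cover $Z$ of very large degree has a rational point over $t$. Functions on $Z$ expand at this point as power series with rational coefficients. If their radii of analytic continuation, one for each place of $\Q$, have product greater than $1$, then the degree of $Z$ is bounded.

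Two local facts make the product large. First, a prime dividing $|T|$ shrinks the radius by a factor that depends only on a Sylow subgroup of $T$, and not on the number of branch points. Second, over a large $q$-adic disc the monodromy reduces to the rotations of the polygon $z^N=w$. The wild inertia group at $q$ realizes these rotations on the fiber, so they fix the rational point. The sheet through that point therefore extends over the whole disc. This enlarges the product by the factor $q^{q/(q-1)}$, independently of $k$.

Sections~\ref{hurwitz} and \ref{polygon} set up the covers, and Section~\ref{statement} states the full-fiber theorem. Sections~\ref{radii} and \ref{degree} provide two tools, which Section~\ref{mainproof} combines into a proof. Section~\ref{fields} deduces Theorems~\ref{A5} and \ref{general}.

\subsection{Related work}
Our geometric input is the full-monodromy theorem of \cite{RV}. The degree bound of Section~\ref{degree} is not new in substance. It descends from the Borel--Dwork criterion \cite{Dw} through work of Andr\'e \cite{An}, and it is a simple form of the holonomy bounds of Calegari, Dimitrov and Tang \cite{CDT}. Its use to bound the index of a Galois group in a fundamental group follows the arithmetic Lefschetz and Nori theorems of Bost \cite{Bo} and Bost--Charles \cite{BC}. For a single cover, Bombieri \cite{Bom} and D\`ebes \cite{De} obtained irreducibility theorems by comparing local expansions at all places. Lemma~\ref{taylor} is an estimate of the kind studied by Dwork and Robba \cite{DR}, and we apply it by rigid patching in the manner of Harbater \cite{Ha}. Our contribution is the choice of family and the two local facts above.

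\section{Hurwitz covers}\label{hurwitz}
In this section we collect what we need about Hurwitz spaces. Throughout, $T$ is a nonabelian finite simple group and $C$ is a conjugacy class of involutions in $T$. Such a class exists by the Feit--Thompson theorem, is rational, and generates $T$.

\subsection{The covers $H_n$}\label{Hn}
Let $\Conf_n$ be the scheme of $n$-point subsets of $\PP^1$. Let $\Hur_n$ be the moduli scheme of connected $T$-covers of $\PP^1$ with $n$ branch points and all local monodromies in $C$. Let $\Hur_n^*$ be its quotient by the outer automorphisms of $T$ that preserve $C$. We use three known results.

\begin{enumerate}
\item[(a)] The map $\Hur_n\to\Conf_n$ is finite \'etale over $\Z[1/|T|]$ \cite[Theorem~4.11]{RW}.
\item[(b)] For large $n$, the components of $\Hur_n(\C)$ are classified by their lifting invariants; this is the Conway--Parker theorem. Moreover each component of $\Hur_n^*(\C)$ has alternating or symmetric monodromy over $\Conf_n(\C)$, and its degree is at least a positive constant times $|C|^n$. See \cite[\S4 and Theorem~5.1]{RV}.
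\item[(c)] The group $\Gal(\overline\Q/\Q)$ permutes the geometric components of $\Hur_n$ that contain a cover with monodromy tuple of the form $(g_1,g_1^{-1},\dots,g_{n/2},g_{n/2}^{-1})$. See \cite[Theorem~3.21]{Fr} and \cite{DE}.
\end{enumerate}

Let $n$ be even and large. Generating tuples as in (c) exist. They all have the same lifting invariant, as one sees by lifting the $g_i$ to a single conjugacy class of the reduced Schur cover and lifting the $g_i^{-1}$ to the inverses. By (b) they lie in one component, and by (c) this component is defined over $\Q$. We write $H_n$ for its image in $\Hur_n^*$. Thus
\[
H_n\longrightarrow\Conf_n
\]
is a cover of $\Q$-varieties that extends to a finite \'etale cover over $\Z[1/|T|]$. Its degree $m$ satisfies $m/n\to\infty$, and its geometric monodromy group contains $A_m$.

Covers can be transported along automorphisms of $\PP^1$. So the action of $\PGL_2$ on $\Conf_n$ lifts to $H_n$, over $\Q$.

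For $T=A_5$ the lifting invariant is trivial and (c) is not needed. In that case $H_n=\Hur_n^*$ and $m\sim15^n/7200$.

\subsection{Tameness}
The following standard fact does not require the branch points to be distinct modulo $q$.

\begin{Lemma}\label{tame}
Let $q\nmid|T|$, let $F$ be a finite extension of $\Q_q$, and let $B\subset\PP^1(F)$ have $n$ elements. Then the wild inertia group of $F$ acts trivially on the fiber of $H_n$ over $B$.
\end{Lemma}

\begin{proof}
Order $B$ and move its first three points to $0,1,\infty$ by an element of $\PGL_2(F)$. We obtain an $F$-point of $M_{0,n}$, and $H_n$ pulls back to a finite \'etale cover of $M_{0,n}$ over $\Z_q$. The compactification $\overline M_{0,n}$ is smooth and proper over $\Z_q$, and its boundary is a relative normal crossings divisor \cite{Kn}. The cover is tame along the boundary, because the generic points of the boundary have characteristic zero.

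Our point extends to an $\cO_F$-point of $\overline M_{0,n}$. Take the strict localization of $\overline M_{0,n}$ at its specialization, and remove the boundary. The inertia group of $F$ acts on the fiber through the tame fundamental group of the resulting scheme. By Abhyankar's lemma that group has order prime to $q$ \cite[XIII, 5.2--5.3]{SGA}.
\end{proof}

\section{The polygon family}\label{polygon}
In this section we restrict $H_n$ to a curve, and check that the restriction is still full.

\subsection{Definition}
Let $N$ be odd and large, and put $n=N+1$. Let $U=\PP^1-\{0,1,\infty\}$, with coordinate $w$. Define $Y_N\to U$ to be the pullback of $H_n$ along
\[
w\longmapsto B_w=\{z:(z-1)(z^N-w)=0\}.
\]
It is a finite \'etale cover of degree $m$, defined over $\Q$.

Define $Y_N'\to\PP^1-\mu_N$ to be the pullback of $H_n$ along $u\mapsto\mu_N\cup\{u\}$. If $u^N=w$, then $z\mapsto u/z$ carries $B_w$ to $\mu_N\cup\{u\}$. Equivariance under $\PGL_2$ therefore gives
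\begin{equation}\label{pullback}
(u\mapsto u^N)^*\,Y_N\;\cong\;Y_N'\qquad\text{over }\PP^1-\mu_N-\{0,\infty\}.
\end{equation}
It is important that $Y_N'$ is unramified at $u=0$ and $u=\infty$.

\subsection{Monodromy}

\begin{Lemma}\label{monodromy}
For large $N$, the geometric monodromy group of $Y_N\to U$ contains $A_m$.
\end{Lemma}

\begin{proof}
By \eqref{pullback} it suffices to treat $Y_N'$. We work over $\C$ and assume $m>n\ge5$. Let $\Conf_{N,1}$ be the space of $n$-point sets with one distinguished point. Its fundamental group has index $n$ in $\pi_1(\Conf_n)$. Proper subgroups of $A_m$ have index at least $m$, so the monodromy group over $\Conf_{N,1}$ still contains $A_m$.

The curve $\PP^1-\mu_N$ is a fiber of the fibration $\Conf_{N,1}\to\Conf_N$. Hence the monodromy group of $Y_N'$ is normalized by $A_m$, and so it is trivial or contains $A_m$. A small loop around a point of $\mu_N$ is conjugate to the square of a standard braid generator. If it acted trivially, then the action of $\pi_1(\Conf_n)$ would factor through $S_n$. This is impossible, since $n!<m!/2$.
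\end{proof}

\section{The full-fiber theorem}\label{statement}
In this section we state the main theorem. Its hypothesis compares two numbers, one attached to the group and one attached to the specialization point.

\subsection{Preliminary definitions}\label{defs}
For a prime $p$, let $\ell_p$ be the least length of a subnormal series with elementary abelian factors in a Sylow $p$-subgroup of $T$. Thus $\ell_p=0$ when $p\nmid|T|$. Put
\[
\rho_p=p^{-\ell_p\,p/(p-1)},\qquad \Lambda(T)=\prod_p\rho_p^{-1}.
\]
Since $p^{\ell_p}$ divides $|T|$, we have $\Lambda(T)\le|T|^2$. The Sylow subgroups of $A_5$ are elementary abelian, so
\begin{equation}\label{LA5}
\Lambda(A_5)=2^2\cdot3^{3/2}\cdot5^{5/4}<156.
\end{equation}

Write a rational number $t>1$ as $t=c/a$, where $a,b,c$ are coprime positive integers with $a+b=c$. Let $\bK(s)=\int_0^{\pi/2}(1-s\sin^2\theta)^{-1/2}\,d\theta$ be the complete elliptic integral. For a prime $q$, with the normalization $|q|_q=1/q$, put
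\[
\alpha(t)=\frac8\pi\,\bK\Bigl(\frac ac\Bigr)\bK\Bigl(\frac bc\Bigr),
\qquad
M(q,t)=\frac{\alpha(t)}{c}\,\Bigl|\frac b{ac}\Bigr|_q\;q^{q/(q-1)}.
\]

\subsection{Statement}

\begin{Theorem}\label{main} {\bf (The full-fiber theorem)}
Let $T$ be a nonabelian finite simple group, let $q$ be a prime not dividing $|T|$, and let $t=c/a>1$ be as above. Suppose that
\begin{enumerate}
\item[1.] $t$ is not a $q$-th power in $\Q_q$, and
\item[2.] $M(q,t)>\Lambda(T)$.
\end{enumerate}
Then for every sufficiently large power $N$ of $q$, the fiber of $Y_N$ over $w=t$ is the spectrum of a full field. This field is unramified at all primes not dividing $q\,abc\,|T|$.
\end{Theorem}

The degrees of these fields tend to infinity with $N$, so there are infinitely many of them. Note that $q$ is odd, since $|T|$ is even.

\section{Splitting radii}\label{radii}
In this section $p$ is any prime, and we work with rigid analytic spaces over $\C_p$. We show that when one branch point moves, the Hurwitz cover splits over a disc whose size does not depend on the number of other branch points. A cover \emph{splits} if it is a disjoint union of copies of its base.

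\subsection{Taylor series}
Fix $r\in|\C_p^\times|$ and let $\cA$ be the affinoid circle $|z|=r$. The derivation $\partial=d/dz$ extends uniquely to any finite \'etale cover of $\cA$.

\begin{Lemma}\label{taylor}
Let $\tilde\cA\to\cA$ be a finite \'etale $T$-torsor, not necessarily connected. For $g\in\cO(\tilde\cA)$ and $j\ge0$, the supremum norms satisfy
\[
\|\partial^jg/j!\|\le\|g\|\,(\rho_p r)^{-j}.
\]
\end{Lemma}

\begin{proof}
The supremum norm on $\cO(\cA)$ is multiplicative. Let $L$ be the completion of the fraction field. Then $\cO(\tilde\cA)\otimes L$ is a product of Galois extensions $E/L$ whose groups are subgroups of $T$. The supremum norm of $g$ is the largest of its absolute values in these fields, since both are computed in the same way from the characteristic polynomial of $g$ over $\cO(\cA)$. So it is enough to prove the estimate in one such $E$.

On Laurent series one has $|\partial^jg/j!|\le|g|r^{-j}$. This bound passes to quotients, by the Leibniz rule, and then to $L$ by continuity. Extend $\partial$ to $E$ and consider the ring homomorphism
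\[
\theta:E\to E[[\eps]],\qquad \theta(g)=\sum_{j\ge0}\frac{\partial^jg}{j!}\,\eps^j.
\]
Say that a subfield $E'$ \emph{has radius} $R$ if $\theta(g)$ converges on $|\eps|<R$ for all $g\in E'$. In that case
\begin{equation}\label{cauchy}
|\partial^jg/j!|\le|g|R^{-j}\qquad(g\in E').
\end{equation}
Indeed, for $s<R$ the Gauss norm $|\cdot|_s$ of radius $s$ is multiplicative, and $|\theta(g)|_s\ge|g|$. Applying this to $g$ and to $1/g$ gives $|\theta(g)|_s=|g|$.

The field $L$ has radius $r$. Let $E_0$ be the maximal unramified extension of $L$ in $E$. Then $E_0=L[\beta]$, where $\beta$ is a root of a monic polynomial $P$ with integral coefficients and $|P'(\beta)|=1$. For $s<r$, applying $\theta$ changes the coefficients of $P$ by series of norm $|\cdot|_s<1$. By Hensel's lemma the new polynomial has a root that converges on $|\eps|\le s$ and has constant term $\beta$. This root is $\theta(\beta)$, by uniqueness in $E[[\eps]]$. So $E_0$ has radius $r$.

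The value group of $L$ is divisible, so there is no tame inertia and $\Gal(E/E_0)$ is a $p$-group. Hence there is a tower $E_0\subseteq E_1\subseteq\dots\subseteq E_{\ell_p}=E$ of elementary abelian $p$-extensions. By Kummer theory $E_{i+1}$ is generated over $E_i$ by elements $\beta$ with $\beta^p=g\in E_i^\times$. Suppose $E_i$ has radius $R$. By \eqref{cauchy}, $\theta(g)=g(1+\eta)$ with $|\eta|_s\le s/R$ for $s<R$. The binomial series
\[
\theta(\beta)=\beta(1+\eta)^{1/p}
\]
converges when $|\eta|_s<p^{-p/(p-1)}$. So $E_{i+1}$ has radius $p^{-p/(p-1)}R$. After $\ell_p$ steps, $E$ has radius $\rho_pr$, and \eqref{cauchy} finishes the proof.
\end{proof}

\subsection{Moving one branch point}

\begin{Proposition}\label{split}
Let $B\subset\PP^1(\C_p)$ have $n-1$ elements, and let $\phi$ be an analytic map from the open unit disc to $\PP^1-B$. Then the pullback of $H_n$ along $\eps\mapsto B\cup\{\phi(\eps)\}$ splits over $|\eps|<\rho_p$.
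\end{Proposition}

\begin{proof}
It suffices to treat $\Hur_n$. Choose the coordinate $z$ so that $\phi(0)=0$, so that $\infty\in B$, and so that the smallest absolute value of a point of $B$ is $1$. The function $\phi$ omits a value of absolute value $1$, so its Taylor coefficients are integral and $|\phi(\eps)|\le|\eps|$. We may therefore assume that $\phi(\eps)=\eps$.

Let $f:X\to\PP^1$ be a point of $\Hur_n$ over $B\cup\{0\}$. Choose $r,\delta\in|\C_p^\times|$ with $r<1$ and $\delta<\rho_pr$, and let $\Delta$ be the disc $|\eps|\le\delta$. We construct a section over $\Delta$ through this point. That is enough, because $\delta$ can be taken arbitrarily close to $\rho_p$.

Cover $\PP^1$ by the discs $\cD=\{|z|\le r\}$ and $\cD'=\{|z|\ge r\}$. They meet in $\cA$, and $\tilde\cA=f^{-1}(\cA)$ is an \'etale $T$-torsor over $\cA$. The translation $\tau(z,\eps)=(z+\eps,\eps)$ is an automorphism of $\cD\times\Delta$ preserving $\cA\times\Delta$. By Lemma~\ref{taylor}, the Taylor series $\theta(g)$ converges on $\tilde\cA\times\Delta$ for every $g\in\cO(\tilde\cA)$. So $\theta$ defines a map $\tilde\tau$ from $\tilde\cA\times\Delta$ to itself, lying over $\tau$ and equal to the identity at $\eps=0$. It commutes with $T$ because $\partial$ does. Being a map of torsors, it is an automorphism.

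Now consider the two $T$-covers
\[
\tau\circ(f\times1):f^{-1}(\cD)\times\Delta\to\cD\times\Delta,
\qquad
f\times1:f^{-1}(\cD')\times\Delta\to\cD'\times\Delta.
\]
The first is branched along $z=\eps$ and the second along $B$. The map $\tilde\tau$ identifies them over $\cA\times\Delta$. They glue to a finite $T$-cover of $\PP^1\times\Delta$, smooth over $\Delta$, whose fiber at $\eps=0$ is $X$. By relative rigid GAGA \cite{Ko}, this cover is algebraic over $\cO(\Delta)$. Its fibers are connected and have local monodromies in $C$, since this is so at $\eps=0$. It therefore defines the required section of $\Hur_n$.
\end{proof}

\section{A degree bound}\label{degree}
In this section we prove the form of the arithmetic holonomy bound that we need; compare \cite{CDT,BC}. Let $x$ be a coordinate on $U$ in which the removed points are $0,1,\infty$, and let $x_0\in U(\Q)$. Let $\psi$ be a universal covering map from the complex unit disc to $\C-\{0,1\}$ with $\psi(0)=x_0$. Put $R_\infty=|\psi'(0)|$.

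\begin{Lemma}\label{bound}
Let positive numbers $R_p$ be given, equal to $1$ for almost all primes $p$, with $R_\infty\prod_pR_p>1$. There is a number $d_0$, depending only on $x_0$ and the $R_p$, with the following property.

Let $Z\to U$ be a connected finite \'etale cover over $\Q$ with a rational point $\xi$ over $x_0$. Suppose that for each $p$ there is an analytic section through $\xi$ over
\[
\{x\in\C_p:|x-x_0|_p<R_p\}-\{0,1\}.
\]
Then $Z\to U$ has degree at most $d_0$.
\end{Lemma}

\begin{proof}
Put $y=x-x_0$, and let $S$ be the set of primes with $R_p\ne1$. Choose $s_\infty<1$, and $s_p<R_p$ for $p\in S$, so that
\[
\gamma:=s_\infty R_\infty\prod_{p\in S}s_p>1.
\]
Put $\phi(v)=\psi(s_\infty v)-x_0$, and
\[
\beta_\infty=\max\Bigl(1,\sup_{|v|\le1}|\phi(v)|\Bigr),\qquad
\beta_p=\max(1,s_p),\qquad
\beta=\beta_\infty\prod_{p\in S}\beta_p.
\]
These choices do not involve $Z$.

Let $d$ be the degree of $Z$. Choose a basis $f_1,\dots,f_d$ of $\Q(Z)$ over $\Q(y)$ consisting of elements integral over $\Z[y]$, and expand them at $\xi$ as series in $\Q[[y]]$. Along the $p$-adic section the $f_i$ are bounded near $x=0$ and $x=1$, by integrality, so they extend across these points. Thus the series converge on $|y|_p<R_p$. For $p\notin S$ they are bounded by $1$ there, so their coefficients are $p$-integral. The map $\psi$ lifts to $Z(\C)$, so the functions $f_i(\phi(v))$ are holomorphic on a neighborhood of $|v|\le1$.

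Let $D\ge1$ and $e=dD$. The $e$ series $y^jf_i$ with $0\le j<D$ are linearly independent over $\Q$. The nonzero elements of their span have exactly $e$ distinct orders of vanishing $n_1<\dots<n_e$, and
\[
\Sigma:=n_1+\dots+n_e\ge e(e-1)/2.
\]
Let $\Omega\in\Q$ be the determinant formed from the coefficients of $y^{n_1},\dots,y^{n_e}$ in the series $y^jf_i$. For a basis of the span with orders $n_1,\dots,n_e$, the corresponding matrix is triangular with nonzero diagonal. So $\Omega\ne0$. The same basis shows that substituting $y=\phi(v)$, and taking coefficients of $v^{n_1},\dots,v^{n_e}$, multiplies the determinant by $\phi'(0)^\Sigma$.

We estimate $\Omega$ at each place, with constants $c_p$ and $c_\infty$ independent of $D$. For $p\notin S$ we have $|\Omega|_p\le1$. For $p\in S$, convergence on $|y|_p\le s_p$ gives
\[
|\Omega|_p\,s_p^{\Sigma}\le(c_p\beta_p^D)^e.
\]
At infinity, Hadamard's inequality and Parseval's formula give
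\[
|\Omega|\,(s_\infty R_\infty)^{\Sigma}\le(c_\infty\beta_\infty^D)^e.
\]
By the product formula,
\[
\frac{dD-1}2\log\gamma\le D\log\beta+O(1).
\]
Letting $D\to\infty$ gives $d\le2\log\beta/\log\gamma$.
\end{proof}

\section{Proof of the full-fiber theorem}\label{mainproof}
In this section we fix $T$, $q$, $t$ as in Theorem~\ref{main}, and let $N=q^k$ be large. We apply Lemma~\ref{bound} with radii that do not depend on $k$.

\subsection{The cover attached to the fiber}
Let $G\subseteq S_m$ be the image of the arithmetic fundamental group $\pi_1(U_\Q,t)$, acting on the fiber of $Y_N$. It contains $A_m$ by Lemma~\ref{monodromy}. Let $\Gamma\subseteq G$ be the image of $\Gal(\overline\Q/\Q)$ under the section given by $t$.

The $\pi_1$-set $G/\Gamma$ defines a connected cover $Z\to U$ over $\Q$, of degree $[G:\Gamma]$. The trivial coset is a rational point $\xi$ over $t$. The cover $Z$ is a quotient of a component of a fiber power of $Y_N$. So any base change that splits $Y_N$ also splits $Z$.

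We use the coordinate $x=1/(1-w)$. It sends $w=\infty,0,1$ to $x=0,1,\infty$, and it sends $t$ to
\[
x_0=-a/b,\qquad\text{with}\quad 1-x_0=c/b.
\]

\subsection{Primes other than $q$}
Let $p\ne q$, and put $r_p=\min(|x_0|_p,|1-x_0|_p)=|ac/b|_p$. On the disc $|x-x_0|_p<r_p$, the function
\[
\frac wt=\frac{x-1}{x_0-1}\cdot\frac{x_0}{x}
\]
satisfies $|w/t-1|_p<1$. As $p\nmid N$, the binomial series gives an analytic function $u(x)$ on this disc with $u^N=w$. It avoids $\mu_N$ because $w\ne1$. By \eqref{pullback} and Proposition~\ref{split}, the cover $Y_N$ splits over the disc about $x_0$ of radius
\begin{equation}\label{Rp}
R_p=\rho_p\,|ac/b|_p.
\end{equation}
So $Z$ has a section through $\xi$ there. Note that $R_p=1$ for almost all $p$.

\subsection{The prime $q$}
Here the cover need not split over the disc that we want. We show that the one sheet through $\xi$ extends.

\begin{Proposition}\label{wild}
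Put $R_q=q^{q/(q-1)}$. The cover $Z$ has an analytic section through $\xi$ over $\{x\in\C_q:|x-x_0|_q<R_q\}-\{0,1\}$.
\end{Proposition}

\begin{proof}
Call this domain $W$. Elements of $1+q^2\Z_q$ are $q$-th powers, so Condition~1 gives $|x_0|_q\le q<R_q$. Hence
\[
W=\{w\in\C_q^\times:|w-1|>q^{-q/(q-1)}\}.
\]

\emph{Step 1: $Z$ splits after taking the $N$-th root of $w$.}
Let $\zeta$ generate $\mu_N$, and put $\varpi=|\zeta-1|$. Then $\varpi^N=q^{-q/(q-1)}$, and $\mu_N$ lies in the disc $|u-1|\le\varpi$. Factoring $u^N-1$ shows that $|u^N-1|=|u-1|^N$ outside this disc, and that $|u^N-1|\le\varpi^N$ inside it. So the preimage of $W$ under $u\mapsto u^N$ is
\[
V=\{u\in\C_q^\times:|u-1|>\varpi\}.
\]
It is connected, and $V\to W$ is a $\mu_N$-torsor. The set $V\cup\{0,\infty\}$ is an open disc in $\PP^1$ disjoint from $\mu_N$. Since $\rho_q=1$, Proposition~\ref{split} shows that $Y_N'$ splits over all of this disc. By \eqref{pullback}, the pullback of $Z$ to $V$ splits.

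Fix $u_0\in V$ with $u_0^N=t$. Let $s:V\to Z$ be the unique analytic lift of $u\mapsto u^N$ with $s(u_0)=\xi$.

\emph{Step 2: wild inertia fixes $s$.}
Let $F=\Q_q(\mu_N)$. Let $I$ be its inertia group and $I_1$ its wild inertia group, both acting on $\C_q$ by continuity. For $\sigma\in I_1$, the map $\sigma\circ s\circ\sigma^{-1}$ is another analytic lift of $u\mapsto u^N$.

As $q$ is odd, the point $u=-1$ lies in $V$ and maps to $w=-1$. All points of $B_{-1}=\{1\}\cup(-\mu_N)$ are defined over $F$. By Lemma~\ref{tame}, $\sigma$ acts trivially on the fiber of $Y_N$ over $w=-1$, and hence on that of $Z$. So the two lifts agree at $u=-1$. Since $V$ is connected, they are equal. Because $\xi$ is rational, we conclude that
\begin{equation}\label{fixed}
s(\sigma u_0)=\sigma(s(u_0))=\xi\qquad(\sigma\in I_1).
\end{equation}

\emph{Step 3: wild inertia realizes all rotations.}
Consider the Kummer character $I\to\mu_N$ given by $\sigma\mapsto\sigma u_0/u_0$. As $\mu_N$ is a $q$-group, $I$ and $I_1$ have the same image. Suppose this image is a proper subgroup. Then $I$ fixes $u_0^{N/q}$, which is a $q$-th root of $t$. This root then lies in the maximal unramified extension of $F$, which is abelian over $\Q_q$.

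By Condition~1, the polynomial $z^q-t$ is irreducible over $\Q_q$. So our root generates a Galois extension of $\Q_q$ of degree $q$, and this extension must contain $\mu_q$. That is impossible, since $[\Q_q(\mu_q):\Q_q]=q-1$. Hence $I_1$ maps onto $\mu_N$.

\emph{Step 4: descent.}
By Step 3 and \eqref{fixed}, we have $s(\zeta u_0)=s(u_0)$. The maps $u\mapsto s(\zeta u)$ and $u\mapsto s(u)$ are both lifts of $u\mapsto u^N$, and they agree at $u_0$. So they are equal, and $s$ descends to a section over $W$.
\end{proof}

\subsection{The archimedean place}
The modular function $\lambda$ is a universal covering of $\C-\{0,1\}$ by the upper half plane. For $0<s<1$, the classical formulas give
\[
\lambda(\tau)=s\quad\text{at}\quad\tau=i\,\frac{\bK(1-s)}{\bK(s)},
\qquad
|\lambda'(\tau)|=\frac4\pi\,s(1-s)\bK(s)^2.
\]
So a universal covering by the unit disc, centered at $s$, has derivative of absolute value
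\[
2\,\mathrm{Im}(\tau)\,|\lambda'(\tau)|=\frac8\pi\,s(1-s)\bK(s)\bK(1-s).
\]
At $s=a/c$ this equals $\alpha(t)ab/c^2$. The automorphism $s\mapsto s/(s-1)$ of $\C-\{0,1\}$ sends $a/c$ to $x_0$, with derivative $-c^2/b^2$. Therefore
\begin{equation}\label{Rinf}
R_\infty=\alpha(t)\,a/b.
\end{equation}

\subsection{End of the proof}
Combining \eqref{Rp}, Proposition~\ref{wild} and \eqref{Rinf} gives
\[
R_\infty\prod_pR_p
=\frac{\alpha(t)a}{b}\cdot q^{q/(q-1)}\cdot\frac1{\Lambda(T)}\cdot\frac b{ac}\,\Bigl|\frac b{ac}\Bigr|_q
=\frac{M(q,t)}{\Lambda(T)}.
\]
This exceeds $1$ by Condition~2. Neither $x_0$ nor any of the radii depends on $k$. So Lemma~\ref{bound} gives $[G:\Gamma]\le d_0$, with $d_0$ independent of $k$.

For large $k$ we have $m>d_0$. Then $\Gamma\cap A_m$ has index less than $m$ in $A_m$, so $\Gamma\supseteq A_m$. Thus the fiber is the spectrum of a full field.

Finally, the discriminant of $(z-1)(az^N-c)$ is $\pm N^N(ac)^{N-1}b^2$. So $B_t$ is a point of $\Conf_n$ over $\Z[1/qabc]$. The assertion about ramification follows from \S\ref{Hn}. \qed

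\section{Full number fields}\label{fields}
In this section we choose specialization points. Condition~1 holds if $\mathrm{ord}_q(t)$ is not divisible by $q$. For a $q$-adic unit $t$, it holds exactly when $t^{q-1}\not\equiv1\pmod{q^2}$.

For Condition~2 we use two estimates. The value $\bK(1/2)=1.8540\ldots$ gives
\begin{equation}\label{two}
M(q,2)>4.37\,q\qquad(q\text{ odd}).
\end{equation}
The inequalities $\bK(s)\ge\pi/2$ and $\bK(1-s)\ge\frac12\log(16/s)$ \cite[\S19.9]{DLMF} give
\begin{equation}\label{log}
\alpha(t)\ge2\log\frac{16c}{\min(a,b)}.
\end{equation}

\subsection{Proof of Theorem~\ref{general}}
The order of $T$ is divisible by $2$ and by an odd prime. Hence $\Lambda(T)>4p$ for every $p\in\cP_T$, and so $q\nmid|T|$.

If $2^{q-1}\not\equiv1\pmod{q^2}$, take $t=2$. Then $abc=2$, and \eqref{two} gives Condition~2. If instead $\cP$ contains the prime factors of $q-1$, take $t=q$. Then $abc=q(q-1)$, and \eqref{log} gives $M(q,q)>2q\log(16q)>4q$. In both cases Theorem~\ref{main} applies. \qed

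\medskip
For example, $\Lambda(\mathrm{PSL}_2(7))<805$ and $\Lambda(\mathrm{Sz}(8))<18645$. So the conjecture holds for $\{2,3,7,211\}$, which omits $5$, and for $\{2,5,7,13,4663\}$, which omits $3$.

\subsection{Proof of Theorem~\ref{A5}}
Take $T=A_5$. By \eqref{LA5}, we need a point $t$ satisfying Condition~1, with $M(q,t)>156$ and with $abc$ supported on $\{2,3,5,q\}$.

For $q\le31$ we use the following points. In each row $\mathrm{ord}_q(t)$ is prime to $q$. The last column comes from \eqref{log}.
\[
\begin{array}{r|c|c|c}
q & t & (a,b,c) & \text{lower bound for }M(q,t)\\
\hline
7 & 7^4 & (1,\ 2^5\cdot3\cdot5^2,\ 7^4) & 204\\
11 & 11^2 & (1,\ 2^3\cdot3\cdot5,\ 11^2) & 211\\
13 & 13 & (1,12,13) & 171\\
17 & 17 & (1,16,17) & 227\\
19 & 19 & (1,18,19) & 255\\
23 & 24/23 & (23,1,24) & 302\\
29 & 30/29 & (29,1,30) & 390\\
31 & 31 & (1,30,31) & 431
\end{array}
\]

Now let $q\ge37$. If $2^{q-1}\not\equiv1\pmod{q^2}$, take $t=2$; then \eqref{two} gives $M(q,2)>161$. Otherwise $q\ge1093$, and by hypothesis $t=3$ or $t=5$ satisfies Condition~1. The corresponding triples are $(1,2,3)$ and $(1,4,5)$. For each of them \eqref{log} gives $M(q,t)>q>156$. \qed

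\subsection{Concluding discussion}\label{conclusion}
Fix $T$, and set aside Wieferich primes. Theorem~\ref{general} then leaves Conjecture~\ref{conj} undecided for only finitely many sets $\cP\supseteq\cP_T$. For $T=A_5$, Theorem~\ref{A5} leaves only $\{2,3,5\}$.

The extra prime plays two roles. Its powers $N$ make the degrees grow, and its wild inertia supplies the factor $q^{q/(q-1)}$ that offsets $\Lambda(T)$. Both roles depend on Proposition~\ref{wild}, whose first two steps use $q\nmid|T|$. For this reason the method does not reach a set $\cP$ in which every prime is needed for the simple group, and sharper constants alone would not change that. The stronger conjecture of \cite{R2}, that the number of full fields of degree $m$ unramified outside $\cP$ is unbounded in $m$, is also not proved here.

\end{document}
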